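\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm,algpseudocode}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\poly}{poly}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\act}{\mathcal{A}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\title{Non-Adaptive Graph Sparsification via Cut Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study cut sparsification of an $n$-vertex graph with integer weights at most $W$ in the \emph{cut query} model of Rubinstein, Schramm and Weinberg (ITCS '18), where a query returns the weight of one chosen cut. We give a \emph{non-adaptive} algorithm that makes $n\cdot\eps^{-6}\log^{O(1)}(nW)$ queries and outputs a sparse graph in which every cut has the correct value up to a factor $1\pm\eps$. For constant $\eps$ and polynomial weights, this is optimal up to logarithmic factors even among adaptive algorithms. The best previous trade-off, due to Kenneth-Mordoch and Krauthgamer (ESA '25), needs $O(r)$ rounds to reach $n^{1+O(1/r)}$ queries. Our queries amount to polylogarithmically many non-adaptive products of the graph Laplacian with random $0/1$ vectors. They follow the subsample-and-hash design of Addanki, McGregor and Musco (ESA '22) for edge counting. As a consequence, we find an exact minimum cut of a simple graph with $\wt O(n)$ queries in two rounds, improving on $\wt O(n^{4/3})$. One round is known to require $\wt\Omega(n^2)$ queries for this task.
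\end{abstract}

\section{Introduction}

Let $G$ be an undirected graph on a known set $V$ of $n$ vertices, with unknown weights $w(u,v)\in\{0,1,\dots,W\}$. We access $G$ through a \emph{cut oracle} \cite{RSW18}, which on input $S\subseteq V$ returns
\[
\cut_G(S)=\sum_{u\in S,\ v\notin S}w(u,v).
\]
Our goal is an \emph{$\eps$-sparsifier} \cite{BK96}: a sparse graph $H$ on $V$ with nonnegative weights such that
\[
(1-\eps)\cut_G(S)\le\cut_H(S)\le(1+\eps)\cut_G(S)\qquad\text{for all }S\subseteq V.
\]
We do not require $H$ to be a subgraph of $G$. Once $H$ is known, minimum cut, all minimum $s$-$t$ cuts, sparsest cut and maximum cut are determined up to $1\pm O(\eps)$, with no further access to $G$.

\head{Cut Query Algorithms.} Rubinstein, Schramm and Weinberg \cite{RSW18} computed sparsifiers and exact minimum cuts of simple graphs with $\wt O(n)$ queries. Later work extended these results to weighted graphs \cite{MN20,PRW24} and reduced the cost of minimum cut in simple graphs to $O(n)$ \cite{AEG22}. See \cite{Ken26,Lee26} for recent developments. All of these algorithms choose queries in response to earlier answers.

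\head{Linear Sketches and Matrix--Vector Products.} A cut query is a special linear measurement of the vector of edge weights. With \emph{arbitrary} linear measurements, $\wt O(n)$ non-adaptive measurements give a sparsifier, for unweighted graphs \cite{AGM12,KLM14} and for weighted graphs \cite{CKL22,LMW26}. The usual sketches hash or subsample individual edges, whereas a cut query can only select vertices. A product of the Laplacian with a $0/1$ vector, on the other hand, costs $O(n)$ cut queries. Jambulapati et al.~\cite{JLM23} recover a spectral approximation of a Laplacian from polylogarithmically many matrix--vector products, but they choose the vectors adaptively.

\head{Rounds of Adaptivity.} An algorithm has $r$ \emph{rounds} if its queries form $r$ batches, each depending only on the answers to earlier batches. It is \emph{non-adaptive} if $r=1$. Assadi, Chakrabarty and Khanna \cite{ACK21} studied rounds for connectivity in this and related models. Kenneth-Mordoch and Krauthgamer \cite{KK25} did so for cut problems. They find a minimum cut of a simple graph with $\wt O(n^{4/3})$ queries in two rounds, and sparsify weighted graphs with $\wt O(rn^{1+(1+\log_nW)/r})$ queries in $O(r)$ rounds for constant $\eps$. To our knowledge, no non-adaptive sparsification algorithm with $n^{2-\Omega(1)}$ queries was known.

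For the simpler task of counting edges with Boolean queries, Addanki, McGregor and Musco \cite{AMM22} showed how to remove adaptivity altogether. They subsample the vertices at all geometric rates, hash each sample into buckets, and query the buckets. A coarse estimate is then refined repeatedly in post-processing, where it decides which sampling rate to trust for each vertex. We carry this plan from a single number to all $2^n$ cut values.

\subsection{Our Contributions}

Our main result is that sparsification with a near-linear number of cut queries needs no adaptivity.

\begin{theorem}\label{thm:main}
For every $\eps\in(0,1)$, there is an algorithm that makes $n\cdot\eps^{-6}\log^{O(1)}(nW)$ non-adaptive cut queries to $G$ and, with probability at least $1-1/n$, returns an $\eps$-sparsifier with $O(n/\eps^2)$ edges. For $W\le\poly(n)$ it runs in polynomial time.
\end{theorem}

The dependence on $n$ is optimal up to logarithmic factors. Indeed, a sparsifier of a perfect matching determines the matching. There are $2^{\Omega(n\log n)}$ perfect matchings and each answer has $O(\log n)$ bits, so $\Omega(n)$ queries are needed in any number of rounds.

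Theorem~\ref{thm:main} follows from a stronger statement about the Laplacian $L_G$.

\begin{theorem}[Theorem~\ref{thm:matvec} restated]\label{thm:intromatvec}
The sparsifier of Theorem~\ref{thm:main} can be computed from the vectors $L_G\one_R$ for $\eps^{-6}\log^{O(1)}(nW)$ random sets $R\subseteq V$, drawn independently of $G$.
\end{theorem}

Thus all cuts of a graph are approximately determined once each vertex reports its degree and its total weight into each of polylogarithmically many common random sets. One further round gives an exact minimum cut.

\begin{theorem}[Theorem~\ref{thm:mincut} restated]\label{thm:intromincut}
There is a two-round algorithm that finds a minimum cut of a simple unweighted graph with probability $1-O(1/n)$, using $n\log^{O(1)}n$ cut queries.
\end{theorem}

Two rounds are necessary. A non-adaptive algorithm with $k$ queries is a linear sketch of $O(k\log n)$ bits, so Zelke's one-pass lower bound for exact minimum cut \cite{Zel11} gives $k=\Omega(n^2/\log n)$.

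\section{Technical Overview}

We first outline the sparsification algorithm and then its application to minimum cut.

\subsection{Sparsification}

Write $z_C=L_G\one_C$ for $C\subseteq V$. Edges inside $C$ cancel in $z_C$, and $\|z_C\|_1=2\cut_G(C)$. If we have recorded $L_G\one_R$, then by symmetry of $L_G$ we know $\sum_{v\in R}z_C(v)$ for \emph{every} $C$. So we hold a linear sketch of each $z_C$. It is reliable for polynomially many sets $C$ chosen independently of the sketch, but not for all $2^n$ sets.

\head{From Cuts to Clusters.} Suppose we had a R\"acke tree of $G$ \cite{Rac02}. This is a hierarchy of clusters in which every $\one_S$ is, up to a constant vector, a signed sum of cluster indicators whose cut values total at most $\log^{O(1)}n\cdot\cut_G(S)$. It then suffices to approximate the matrix with entries $\one_C^\top L_G\one_D/\sqrt{\cut_G(C)\cut_G(D)}$, indexed by clusters, to error $\eps/\log^{O(1)}n$ in operator norm.

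\head{Subsampling Vertices.} As in \cite{AMM22}, we subsample vertices at geometric rates and hash them into buckets. A cluster $C$ then recovers a vertex $v$ with probability proportional to $|z_C(v)|/\cut_G(C)$. This goes back to level-set and precision sampling in data streams \cite{IW05,AKO11} and to the Count-Min sketch \cite{CM05}. It gives an essentially unbiased estimate of every row of our matrix.

\head{Shared Samples.} If rows were sampled independently, matrix concentration would finish the proof, as it does for additive sparsifiers \cite{FKM23}. But the clusters are unknown at query time, so they must all use the \emph{same} vertex sample. In a $d$-regular graph, for instance, every vertex learns its neighbors in one common set of $\wt O(n/d)$ vertices. The natural estimator gives each of those vertices degree about $d^2$. This is the main obstacle.

\head{Flat Subspaces.} We split the sampled vertices at a scale $\sigma$. A sampled vertex is \emph{heavy} if the clusters recovering it have total cut value above $\sigma$, and \emph{light} otherwise. The heavy samples reveal a subspace that nearly contains the column space of the heavy part of the matrix. This subspace is \emph{flat}, meaning that its projector has small diagonal entries. The light part is estimated well on any flat subspace. We can sample from both sides of the matrix, so each side supplies the flat subspaces that the other needs. A telescoping identity over all scales then assembles the whole matrix. The use of sampled columns to find a subspace and sampled rows to fit it comes from CUR decompositions \cite{DKM06}. The scale-by-scale combination is the new step.

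\head{Refinement Without New Queries.} A R\"acke tree of a constant-factor approximation of $G$ is good enough. We start from $G$ plus a heavy complete graph, whose cuts are known up to a factor of two. We then halve the added weight repeatedly, and take the tree for each step from the output of the previous one. Each step uses its own sketches, all recorded at the outset. Such chains are standard \cite{LMP13,KLM14}. Lin, Mirrokni and Woodruff \cite{LMW26} recently used one in turnstile streams to choose the cuts on which a sketch is evaluated.

\subsection{Minimum Cut}

We follow \cite{RSW18} and the two-pass streaming algorithm of \cite{AD21}. The sparsifier identifies all near-minimum cuts. In a simple graph, the non-singleton ones contain only $O(n)$ edges in total. The second round learns the contracted graph formed by those edges.

\section{Preliminaries}

For disjoint $C,D\subseteq V$, let $w(C,D)$ be the total weight between them. The Laplacian $L$ satisfies $\one_S^\top L\one_S=\cut(S)$. The vector $z_C=L\one_C$ has $z_C(v)=w(v,V\setminus C)$ for $v\in C$ and $z_C(v)=-w(v,C)$ for $v\notin C$. We write $\|\cdot\|$ for the Euclidean and operator norms.

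Let $\ell=\lceil\log_2(nW)\rceil$. We assume $\eps\ge1/n$, since otherwise we can afford all $n$ columns of $L_G$. An event holds \emph{with high probability} (w.h.p.) if it fails with probability at most $(nW)^{-c}$, where $c$ is as large a constant as we wish. We will take union bounds over $\poly(n,\ell)$ such events. In running times, we treat eigendecomposition and approximate semidefinite programming as polynomial-time primitives.

\begin{fact}\label{fact:sim}
The vector $L_G\one_R$ can be computed from $2n+1$ non-adaptive cut queries.
\end{fact}
\begin{proof}
Its entry at $u\notin R$ is $\frac12(\cut(R\cup\{u\})-\cut(R)-\cut(\{u\}))$. Its entry at $u\in R$ is $\frac12(\cut(R)+\cut(\{u\})-\cut(R\setminus\{u\}))$.
\end{proof}

\begin{lemma}[Matrix Bernstein inequality \cite{Tro12}]\label{lem:bern}
Let $Z_x$ be independent mean-zero $d_1\times d_2$ matrices with $\|Z_x\|\le b$. Suppose that $\sum_x\mathbb E Z_xZ_x^\top$ and $\sum_x\mathbb E Z_x^\top Z_x$ have norm at most $\nu$. Then
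\[
\Pr\Big[\big\|\textstyle\sum_xZ_x\big\|\ge u\Big]\le(d_1+d_2)\exp\Big(-\frac{u^2/2}{\nu+bu/3}\Big).
\]
In particular, if $d_1,d_2\le n$, then $\|\sum_xZ_x\|=O(\sqrt{\nu\ell}+b\ell)$ w.h.p.
\end{lemma}

\begin{lemma}[R\"acke trees \cite{Rac02,RST14}]\label{lem:tree}
There are $h=O(\log n)$ and $q=O(\log^4n)$ such that every connected weighted graph $H$ on $V$ has a rooted tree of height at most $h$, with leaf set $V$, with the following property. Identify each node with the set $C$ of leaves below it, and give the edge above it capacity $\cut_H(C)$. Then every $S\subseteq V$ can be separated from $V\setminus S$ by deleting tree edges of total capacity at most $q\cdot\cut_H(S)$. If the ratio of the edge weights is at most $\poly(n)$, such a tree can be found in randomized polynomial time.
\end{lemma}

We may assume that every internal node has at least two children. For larger weights we find the tree by exhaustive search, which costs no queries.

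\head{Parameters.} Let $\eps_0=\eps/4$ and $\gamma_j=W2^{-j}$. Let $J$ be the least integer with $\gamma_J\le\eps_0/n^2$. Define the \emph{scales} $\sigma_a=2^{a-1}\gamma_J$ for $a=0,\dots,\Lambda$, where $\Lambda$ is the least integer with $\sigma_\Lambda\ge2Wn^3$. Then $J,\Lambda=O(\ell)$. Set
\[
\theta=\frac{\eps_0}{c_1qh\Lambda},\qquad t=\Big\lceil\frac{c_2\ell}{\theta^4}\Big\rceil,\qquad\eta=\frac{\theta^2}{80\Lambda},\qquad B=\Big\lceil\frac{16t}{\eta}\Big\rceil .
\]
Here $c_2$ is a sufficiently large integer constant, and $c_1$ is a sufficiently large constant chosen after it. Let $N$ be the least power of two that is at least $\max\{t,n/\eta\}$. None of these parameters depends on the edges of $G$.

\section{Non-adaptive algorithm for sparsification}

Section~\ref{sec:sketch} describes the queries. Section~\ref{sec:block} uses them to approximate the Laplacian between two partitions of $V$, and Section~\ref{sec:sparsify} builds the sparsifier. In the first two subsections, $w$, $\cut$ and $L$ refer to an arbitrary fixed graph $F$ on $V$ with nonnegative weights.

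\subsection{Recovering the sampled vertices}\label{sec:sketch}

A \emph{token} is a pair $x=(v,s)\in V\times\{1,\dots,N\}$. One should think of it as the vertex $v$ equipped with the threshold $s/N$.

\begin{algorithm}[ht]
\caption{\textsc{Vertex-Sketch}: Subsample, hash and measure}\label{alg:sketch}
\begin{algorithmic}[1]
\State Make each token \emph{active} independently with probability $t/N$. Let $\act$ be the set of active tokens.
\For{$i=0,1,\dots,\log_2N$}
\State $R_i\gets\{v: (v,s)\in\act\text{ for some }2^i\le s<2^{i+1}\}$.
\State Repeat $c_2\ell$ times: assign each vertex of $R_i$ independently to one of $B$ uniformly random buckets.
\EndFor
\State Record $L\one_R$ for every bucket $R$.
\end{algorithmic}
\end{algorithm}

For any set $C$ and any bucket $R$, we can compute the bucket sum $\sum_{v\in R}z_C(v)=\one_C^\top L\one_R$. For an active token $x=(v,s)$ with $2^i\le s<2^{i+1}$, let $\wh z_C(x)$ be the median of these sums over the $c_2\ell$ buckets of $R_i$ that contain $v$.

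\begin{lemma}\label{lem:recover}
Fix $C\subseteq V$ and a positive $\alpha\ge\cut(C)$. W.h.p., every active token $x=(v,s)$ satisfies $|\wh z_C(x)-z_C(v)|\le\eta s\alpha/N$.
\end{lemma}
\begin{proof}
Fix $i$. Let $\tau=2^i\alpha/N$ and $m_u=\min\{1,|z_C(u)|/\tau\}$. Vertices belong to $R_i$ independently, each with probability at most $t2^i/N$. Since $\|z_C\|_1\le2\alpha$, the sum $\sum_{u\in R_i}m_u$ has mean at most $2t$. By a Chernoff bound it is at most $4t$ w.h.p. Fix such an $R_i$, and let $v\in R_i$.

In one repetition, the sum of $m_u$ over the other vertices in the bucket of $v$ has mean at most $4t/B\le\eta/4$. With probability at least $3/4$ it is therefore less than $\eta<1$. In that case none of its terms is truncated, so the bucket sum is within $\eta\tau$ of $z_C(v)$. W.h.p.\ the same holds for the median. Finally, $\tau\le s\alpha/N$.
\end{proof}

We also record how sums over active tokens concentrate.

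\begin{fact}\label{fact:psd}
Let $Q_x$ be fixed positive semidefinite matrices of dimension at most $n$, one for each token. Suppose $\|Q_x\|\le b$ and $\frac1N\sum_xQ_x\preceq\mu I$. Then w.h.p.
\[
\Big\|\frac1t\sum_{x\in\act}Q_x-\frac1N\sum_xQ_x\Big\|=O\Big(\sqrt{b\mu\ell/t}+b\ell/t\Big).
\]
\end{fact}
\begin{proof}
Apply Lemma~\ref{lem:bern} to $Z_x=(\one[x\in\act]-t/N)Q_x/t$. These matrices have norm at most $b/t$, and $\nu\le b\mu/t$.
\end{proof}

\subsection{Estimating the Laplacian between two partitions}\label{sec:block}

Fix partitions $\cP$ and $\cQ$ of $V$ such that $\cP$ refines $\cQ$. Suppose that for each part $C$ of either partition we know a number $\alpha_C$ with
\begin{equation}\label{eq:alpha}
\max\{\cut(C),\gamma_J\}\le\alpha_C\le2Wn^2 .
\end{equation}
We want to estimate the $\cP\times\cQ$ matrix
\[
M_{\cP\cQ}(C,D)=\frac{\one_C^\top L\one_D}{\sqrt{\alpha_C\alpha_D}}.
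\]
It can be written as $\Phi-T$, where $T$ accounts for disjoint pairs and $\Phi$ for nested pairs:
\[
T(C,D)=\frac{w(C,D)}{\sqrt{\alpha_C\alpha_D}}\ \text{ if }C\cap D=\emptyset,\qquad
\Phi(C,D)=\frac{r_C}{\sqrt{\alpha_C\alpha_D}}\ \text{ if }C\subseteq D.
\]
Here $r_C=w(C,V\setminus D)$ for the part $D\in\cQ$ containing $C$. All other entries of $T$ and $\Phi$ are zero.

For $K\subseteq\cP$, put $\alpha(K)=\sum_{C\in K}\alpha_C$ and $k(K)=\sum_{C\in K}\sqrt{\alpha_C}\,e_C\in\mathbb R^{\cP}$, so that $\|k(K)\|^2=\alpha(K)$. Let $D(v)$ be the part of $\cQ$ containing $v$. For a token $x=(v,s)$, put $f_x=e_{D(v)}/\sqrt{\alpha_{D(v)}}\in\mathbb R^{\cQ}$. If $x$ is active, the sketch determines the set of parts that \emph{recover} it:
\[
\wt K_x=\{C\in\cP:\ C\cap D(v)=\emptyset\ \text{ and }\ -\wh z_C(x)\ge s\alpha_C/N\}.
\]

\begin{algorithm}[ht]
\caption{\textsc{Block-Estimator}: Approximate $M_{\cP\cQ}$}\label{alg:block}
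\begin{algorithmic}[1]
\Statex \textbf{Input:} $\cP$, $\cQ$, the numbers $\alpha_C$, and two independent runs of \textsc{Vertex-Sketch} on $F$.
\State $\Pi_0\gets I$.
\For{$a=1,\dots,\Lambda$}
\State From the first sketch, $\wt\Gamma_a\gets\frac1t\sum_{x\in\act:\ \alpha(\wt K_x)>\sigma_a}k(\wt K_x)k(\wt K_x)^\top/\alpha(\wt K_x)$.
\State $\Pi_a\gets$ the orthogonal projector onto the eigenvectors of $\wt\Gamma_a$ with eigenvalue at least $\theta^2$.
\State From the second sketch, $\wt T_a\gets\frac1t\sum_{x\in\act:\ \alpha(\wt K_x)\le\sigma_a}k(\wt K_x)f_x^\top$.
\EndFor
\State Repeat the steps above with $\cP$ and $\cQ$ exchanged, obtaining $\Pi'_a$ and $\wt T'_a$.
\State Let $X_a=\Pi_0\Pi_1\cdots\Pi_a$ and $Y_a=\Pi'_a\cdots\Pi'_1\Pi'_0$.
\State $\wh T\gets\sum_{a=1}^{\Lambda}\Big(X_{a-1}(I-\Pi_a)\wt T_aY_{a-1}+X_a(\wt T'_a)^\top(I-\Pi'_a)Y_{a-1}\Big)$.
\State From the first sketch, $\wh r_C\gets\alpha_C\cdot\max\{0,\ \frac1t|\{x\in\act:C\in\wt K_x\}|-\theta^2\}$ for $C\in\cP$.
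\State Form $\wh\Phi$ from the $\wh r_C$ as $\Phi$ is formed from the $r_C$. \Return $\wh\Phi-\wh T$.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:block}
If $\cP$, $\cQ$ and the numbers $\alpha_C$ are fixed independently of the two sketches, then w.h.p.\ Algorithm~\ref{alg:block} returns a matrix within $O(\Lambda\theta)$ of $M_{\cP\cQ}$ in operator norm.
\end{lemma}

\subsubsection{Proof of Lemma~\ref{lem:block}}

Claims~\ref{cl:round}--\ref{cl:light} do not use that $\cP$ refines $\cQ$. They therefore also hold with the partitions exchanged, which replaces $T$ by $T^\top$.

Let $b_C(v)=w(v,C)$ if $C\cap D(v)=\emptyset$, and $b_C(v)=0$ otherwise. Then
\begin{equation}\label{eq:sums}
T(C,D)=\frac{\sum_{v\in D}b_C(v)}{\sqrt{\alpha_C\alpha_D}},\qquad\sum_{v\in V}b_C(v)\le\alpha_C,\qquad\sum_{v\in D}\sum_{C\in\cP}b_C(v)\le\alpha_D .
\end{equation}
For every token $x=(v,s)$, active or not, define the deterministic sets
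\[
K_x=\{C:b_C(v)\ge s\alpha_C/N\},\qquad K_x^{\pm}=\{C:b_C(v)\ge(1\mp\eta)s\alpha_C/N\}.
\]
Clearly $K_x^-\subseteq K_x\subseteq K_x^+$. By Lemma~\ref{lem:recover}, w.h.p.\ we also have
\begin{equation}\label{eq:sandwich}
K_x^-\subseteq\wt K_x\subseteq K_x^+\qquad\text{for every active token of either sketch.}
\end{equation}
The concentration bounds below involve only the sets $K_x$, $K_x^\pm$ and the independent activations. The sets $\wt K_x$ enter only through \eqref{eq:sandwich}.

For fixed $v$ and $C$, exactly $\lfloor Nb_C(v)/\alpha_C\rfloor$ values of $s$ have $C\in K_{(v,s)}$. At most $2Nb_C(v)/\alpha_C$ values have $C\in K^+_{(v,s)}$. Hence \eqref{eq:sums} gives
\begin{equation}\label{eq:counts}
|\{x:C\in K_x\}|\le N,\qquad|\{x:C\in K^+_x\}|\le2N,\qquad\frac1N\sum_x\alpha(K_x^+)f_xf_x^\top\preceq2I .
\end{equation}
By Cauchy--Schwarz, every $y\in\mathbb R^\cP$ and $K\subseteq\cP$ satisfy
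\begin{equation}\label{eq:cs}
\Big(\sum_{C\in K}\sqrt{\alpha_C}\,|y_C|\Big)^2\le\alpha(K)\sum_{C\in K}y_C^2 .
\end{equation}
Write $k_x=k(K_x)$. Combining \eqref{eq:cs} with the first bound in \eqref{eq:counts}, we obtain
\begin{equation}\label{eq:gram}
\frac1N\sum_{x:\ K_x\ne\emptyset}\frac{k_xk_x^\top}{\alpha(K_x)}\preceq I .
\end{equation}
We split $T$ at scale $a$ into a light and a heavy part:
\[
T_a^{\le}=\frac1N\sum_{x:\ \alpha(K_x)\le\sigma_a}k_xf_x^\top,\qquad T_a^{>}=\frac1N\sum_{x:\ \alpha(K_x)>\sigma_a}k_xf_x^\top .
\]

\begin{claim}\label{cl:round}
$\|T-T_a^{\le}-T_a^{>}\|\le\theta$.
\end{claim}
\begin{proof}
The difference has entries $E(C,D)/\sqrt{\alpha_C\alpha_D}$, where
\[
E(C,D)=\sum_{v\in D}\Big(b_C(v)-\frac{\alpha_C}{N}\Big\lfloor\frac{Nb_C(v)}{\alpha_C}\Big\rfloor\Big)\ge0.
\]
Row $C$ of $E$ sums to at most $n\alpha_C/N$, and column $D$ sums to at most $\alpha_D$. So for unit vectors $y$ and $g$,
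\[
\sum_{C,D}\frac{E(C,D)|y_Cg_D|}{\sqrt{\alpha_C\alpha_D}}\le\Big(\sum_{C,D}\frac{E(C,D)y_C^2}{\alpha_C}\Big)^{1/2}\Big(\sum_{C,D}\frac{E(C,D)g_D^2}{\alpha_D}\Big)^{1/2}\le\sqrt{n/N}\le\theta.\qedhere
\]
\end{proof}

Next we isolate the places where recovery errors can matter.

\begin{definition}[Stable tokens]
A token $x$ is \emph{unstable} if $\alpha(K_x^-)\le\sigma_a<\alpha(K_x^+)$ for some $a\in\{0,\dots,\Lambda\}$, and \emph{stable} otherwise. Let $U_x=K_x^+$ if $x$ is unstable, and $U_x=K_x^+\setminus K_x^-$ if $x$ is stable.
\end{definition}

By \eqref{eq:alpha}, every nonempty $K\subseteq\cP$ has $\sigma_0<\alpha(K)\le\sigma_\Lambda$. So a stable token has $\alpha(K_x^+)\le2\alpha(K_x^-)$. If it is active, then $\alpha(K_x)$ and $\alpha(\wt K_x)$ lie on the same side of every scale. For all active tokens, $K_x\triangle\wt K_x\subseteq U_x$.

\begin{claim}\label{cl:doubt}
W.h.p., in each sketch, every $C\in\cP$ lies in $K_x^+$ for at most $3t$ active tokens, and in $U_x$ for at most $\theta^2t/4$ active tokens.
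\end{claim}
\begin{proof}
The first statement follows from \eqref{eq:counts} and Fact~\ref{fact:psd} in dimension one.

For the second, fix $v$ and let $\rho=Nb_C(v)/\alpha_C$. We count the values of $s$ with $C\in U_{(v,s)}$. All of them satisfy $s\le\rho/(1-\eta)\le2\rho$. Those with $C\in K^+_{(v,s)}\setminus K^-_{(v,s)}$ lie in the interval $(\rho/(1+\eta),\rho/(1-\eta)]$, so there are at most $4\eta\rho+1$ of them.

Now fix a scale $\sigma_a$. The function $\psi(\xi)=\alpha(\{C':b_{C'}(v)\ge\xi\alpha_{C'}/N\})$ is non-increasing. The token $(v,s)$ is unstable at this scale exactly when $\psi((1+\eta)s)\le\sigma_a<\psi((1-\eta)s)$. If $s<s'\le2\rho$ both have this property, then $(1-\eta)s'<(1+\eta)s$, and so $s'-s<4\eta\rho$. Thus each scale also contributes at most $4\eta\rho+1$ values.

The values $\rho$ sum to at most $N$ over all $v$. The total number of tokens with $C\in U_x$ is therefore at most
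\[
(\Lambda+2)(4\eta N+n)\le10\Lambda\eta N=\theta^2N/8.
\]
Fact~\ref{fact:psd} with $b=1$ and $\mu=\theta^2/8$ completes the proof.
\end{proof}

\begin{definition}[Flat projectors]
An orthogonal projector $\Pi$ on $\mathbb R^\cP$ or $\mathbb R^\cQ$ is \emph{$\sigma$-flat} if $\Pi(C,C)\le6\alpha_C/(\theta^2\sigma)$ for every part $C$.
\end{definition}

The first sketch finds flat projectors that capture the heavy parts.

\begin{claim}\label{cl:heavy}
We have $\Pi_\Lambda=0$. W.h.p., $\Pi_a$ is $2\sigma_a$-flat for all $a\ge0$, and $\|(I-\Pi_a)T_a^{>}\|\le4\theta$ for all $a\ge1$.
\end{claim}
\begin{proof}
No set $K$ has $\alpha(K)>\sigma_\Lambda$, so $\Pi_\Lambda=0$. The identity $\Pi_0$ is $2\sigma_0$-flat because $\alpha_C\ge2\sigma_0$. For $a\ge1$, we have $\Pi_a\preceq\wt\Gamma_a/\theta^2$, and Claim~\ref{cl:doubt} gives $\wt\Gamma_a(C,C)\le3\alpha_C/\sigma_a$. This proves flatness.

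Call $x$ heavy if $\alpha(K_x)>\sigma_a$, and let
\[
\Gamma_a=\frac1N\sum_{x\text{ heavy}}\frac{k_xk_x^\top}{\alpha(K_x)},\qquad\Gamma_a^{\act}=\frac1t\sum_{x\in\act\text{ heavy}}\frac{k_xk_x^\top}{\alpha(K_x)} .
\]
By \eqref{eq:gram} and Fact~\ref{fact:psd} with $b=\mu=1$, w.h.p.\ $\|\Gamma_a^\act-\Gamma_a\|\le\theta^2$.

Let $y$ be a unit vector in the kernel of $\Pi_a$, so that $y^\top\wt\Gamma_ay\le\theta^2$. Consider an active heavy token $x$. If $x$ is unstable, then \eqref{eq:cs} gives $(y^\top k_x)^2/\alpha(K_x)\le\sum_{C\in U_x}y_C^2$. If $x$ is stable, then it contributes to $\wt\Gamma_a$, and both $\alpha(\wt K_x)$ and $\alpha(U_x)$ are at most $2\alpha(K_x)$. Writing $k_x=k(\wt K_x)+(k_x-k(\wt K_x))$ and applying \eqref{eq:cs} to $U_x$, we get
\[
\frac{(y^\top k_x)^2}{\alpha(K_x)}\le\frac{4\,(y^\top k(\wt K_x))^2}{\alpha(\wt K_x)}+4\sum_{C\in U_x}y_C^2 .
\]
Summing over tokens and using Claim~\ref{cl:doubt} gives $y^\top\Gamma_a^\act y\le4\theta^2+\theta^2$. Hence $y^\top\Gamma_ay\le6\theta^2$. For any unit vector $g$, Cauchy--Schwarz and \eqref{eq:counts} now give
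\[
|y^\top T_a^>g|\le(y^\top\Gamma_ay)^{1/2}\Big(\frac1N\sum_x\alpha(K_x)(f_x^\top g)^2\Big)^{1/2}\le\sqrt{12}\,\theta.\qedhere
\]
\end{proof}

The second sketch estimates the light parts on flat subspaces.

\begin{claim}\label{cl:light}
Let $a\ge1$, and let $\Pi'$ be a $\sigma_a$-flat projector on $\mathbb R^\cQ$ that is fixed independently of the second sketch. W.h.p., $\|(\wt T_a-T_a^{\le})\Pi'\|=O(\theta)$.
\end{claim}
\begin{proof}
Put $\sigma=\sigma_a$, $\phi=6/\theta^2$ and $g_x=\Pi'f_x$. Flatness says that $\|g_x\|^2\le\phi/\sigma$. Call $x$ light if $\alpha(K_x)\le\sigma$, and let $T^\act=\frac1t\sum_{x\in\act\text{ light}}k_xf_x^\top$. We bound the sampling error and the recovery error separately.

\emph{Sampling error.} The matrix $(T^\act-T_a^\le)\Pi'$ is the sum, over light tokens, of the independent mean-zero matrices $Z_x=(\one[x\in\act]-t/N)\,k_xg_x^\top/t$. Each has norm at most $\sqrt\phi/t$. By \eqref{eq:gram} and \eqref{eq:counts},
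\[
\sum_x\mathbb EZ_xZ_x^\top\preceq\frac{\phi}{tN}\sum_{x\text{ light}}\frac{k_xk_x^\top}{\sigma}\preceq\frac\phi tI,\qquad
\sum_x\mathbb EZ_x^\top Z_x\preceq\frac1{tN}\sum_x\alpha(K_x)g_xg_x^\top\preceq\frac2tI .
\]
Lemma~\ref{lem:bern} bounds the sum by $O(\sqrt{\phi\ell/t}+\sqrt\phi\,\ell/t)=O(\theta)$ w.h.p.

\emph{Recovery error.} We have $(\wt T_a-T^\act)\Pi'=\frac1t\sum_{x\in\act}d_xg_x^\top$, where
\[
d_x=\one[\alpha(\wt K_x)\le\sigma]\,k(\wt K_x)-\one[\alpha(K_x)\le\sigma]\,k_x .
\]
Each entry satisfies $|d_x(C)|\le\sqrt{\alpha_C}$. The support of $d_x$ lies in $U_x$, because the two indicators agree when $x$ is stable. The support also has $\alpha$-weight at most $\mu_x=\min\{2\sigma,\alpha(K_x^+)\}$. So \eqref{eq:cs} gives $(y^\top d_x)^2\le\mu_x\sum_{C\in U_x}y_C^2$ for every $y$.

The matrices $\mu_xg_xg_x^\top$ are fixed and have norm at most $2\phi$. By \eqref{eq:counts}, $\frac1N\sum_x\mu_xg_xg_x^\top\preceq2I$. Fact~\ref{fact:psd} therefore gives $\frac1t\sum_{x\in\act}\mu_xg_xg_x^\top\preceq3I$ w.h.p. For unit vectors $y$ and $g$, Claim~\ref{cl:doubt} now yields
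\[
\frac1t\sum_{x\in\act}|y^\top d_x|\,|g_x^\top g|\le\Big(\frac1t\sum_{x\in\act}\sum_{C\in U_x}y_C^2\Big)^{1/2}\Big(\frac1t\sum_{x\in\act}\mu_x(g_x^\top g)^2\Big)^{1/2}\le\frac{\sqrt3}{2}\,\theta.\qedhere
\]
\end{proof}

\begin{claim}\label{cl:T}
W.h.p., $\|\wh T-T\|=O(\Lambda\theta)$.
\end{claim}
\begin{proof}
All projectors are determined by the first sketch. Fix its outcome, and assume that Claim~\ref{cl:heavy} holds for both orders of the partitions. Then $\Pi'_{a-1}$ and $\Pi_a$ are both $\sigma_a$-flat. Claims~\ref{cl:round}, \ref{cl:heavy} and~\ref{cl:light}, applied in both orders, give w.h.p.
\begin{equation}\label{eq:two}
\|(I-\Pi_a)(\wt T_a-T)\Pi'_{a-1}\|=O(\theta),\qquad\|\Pi_a((\wt T'_a)^\top-T)(I-\Pi'_a)\|=O(\theta).
\end{equation}
Since $X_a=X_{a-1}\Pi_a$ and $Y_a=\Pi'_aY_{a-1}$, we have
\[
X_{a-1}TY_{a-1}-X_aTY_a=X_{a-1}(I-\Pi_a)TY_{a-1}+X_aT(I-\Pi'_a)Y_{a-1}.
\]
Sum this over $a=1,\dots,\Lambda$. The left side telescopes to $T$, because $X_0$ and $Y_0$ are identities and $X_\Lambda=0$. The right side becomes the formula for $\wh T$, with $T$ in place of each estimate. Finally, $Y_{a-1}=\Pi'_{a-1}Y_{a-1}$ and $X_a=X_a\Pi_a$, and all $X_a$ and $Y_a$ have norm at most one. By \eqref{eq:two}, each of the $2\Lambda$ terms is therefore in error by $O(\theta)$.
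\end{proof}

\begin{claim}\label{cl:Phi}
W.h.p., $\|\wh\Phi-\Phi\|\le\sqrt2\,\theta$.
\end{claim}
\begin{proof}
Since $\cP$ refines $\cQ$, we have $r_C=\sum_vb_C(v)$. Thus $\frac1N|\{x:C\in K_x\}|$ is within $n/N\le\theta^2/4$ of $r_C/\alpha_C$. Passing to active tokens changes this quantity by at most $\theta^2/2$ w.h.p., by Fact~\ref{fact:psd}. Passing from $K_x$ to $\wt K_x$ changes it by at most $\theta^2/4$, by Claim~\ref{cl:doubt}. It follows that
\[
0\le r_C-\wh r_C\le\min\{r_C,\ 2\theta^2\alpha_C\}.
\]
Each row of $\wh\Phi-\Phi$ has at most one nonzero entry, so its columns are orthogonal. Column $D$ has squared norm
\[
\sum_{C\subseteq D}\frac{(r_C-\wh r_C)^2}{\alpha_C\alpha_D}\le\frac{2\theta^2}{\alpha_D}\sum_{C\subseteq D}r_C=\frac{2\theta^2\cut(D)}{\alpha_D}\le2\theta^2.\qedhere
\]
\end{proof}

Claims~\ref{cl:T} and~\ref{cl:Phi} together prove Lemma~\ref{lem:block}.

\subsection{Sparsification}\label{sec:sparsify}

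Let $G_j$ be obtained from $G$ by adding $\gamma_j$ to the weight of every pair of vertices. All weights of $G_j$ lie in $[\gamma_j,2W]$. Since the added graph is known, a sketch of $G$ can be converted into a sketch of $G_j$ without queries.

\begin{algorithm}[ht]
\caption{\textsc{Sparsifier}: Non-adaptive cut sparsification}\label{alg:main}
\begin{algorithmic}[1]
\State Run \textsc{Vertex-Sketch} on $G$ independently $2(J+1)$ times. \Comment{The only access to $G$.}
\State $H_0\gets$ the complete graph with all weights $2W$.
\For{$j=0,1,\dots,J$}
\State Compute a R\"acke tree of $H_j$. Let $\cP_i$ be the partition at depth $i\in\{1,\dots,h\}$, where each leaf is repeated at all greater depths. Set $\alpha_C\gets\cut_{H_j}(C)$.
\State Let $P$ have one column $\one_C/\sqrt{\alpha_C}$ for each $i$ and each $C\in\cP_i$.
\State Convert the $j$th pair of sketches into sketches of $G_j$.
\State Run \textsc{Block-Estimator} on $(\cP_i,\cP_{i'})$ for all $i\ge i'$. Use the results, and their transposes for $i<i'$, as the blocks of a matrix $\wh M$.
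\State $H'_j\gets$ a graph with all weights in $[\gamma_j,2W]$ minimizing $\|P^\top L_{H'_j}P-\wh M\|$ up to additive error $\theta$.
\State $H_{j+1}\gets\frac32H'_j$.
\EndFor
\State Delete from $H'_J$ every edge $uv$ whose minimum $u$-$v$ cut in $H'_J$ is less than $1/2$.
\State \Return an $\eps_0$-sparsifier of the remaining graph with $O(n/\eps^2)$ edges, computed by \cite{BSS12}.
\end{algorithmic}
\end{algorithm}

The minimization defining $H'_j$ is a semidefinite program in the edge weights. The last line uses the theorem of Batson, Spielman and Srivastava \cite{BSS12}, by which every explicitly given weighted graph has an $\eps_0$-sparsifier with $O(n/\eps_0^2)$ edges, computable in deterministic polynomial time.

\begin{theorem}\label{thm:matvec}
Algorithm~\ref{alg:main} evaluates $L_G\one_R$ for $\eps^{-6}\log^{O(1)}(nW)$ sets $R$, drawn independently of $G$. With probability at least $1-1/n$, it returns an $\eps$-sparsifier of $G$ with $O(n/\eps^2)$ edges. For $W\le\poly(n)$ it runs in polynomial time.
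\end{theorem}

\subsubsection{Proof of Theorems~\ref{thm:matvec} and~\ref{thm:main}}

We first show that each iteration turns a constant-factor approximation into an accurate one.

\begin{lemma}\label{lem:refine}
Fix all random choices made for the iterations before $j$. Suppose that $\cut_{G_j}(S)\le\cut_{H_j}(S)\le4\cut_{G_j}(S)$ for all $S$. Then w.h.p.\ $|\cut_{H'_j}(S)-\cut_{G_j}(S)|\le\eps_0\cut_{G_j}(S)$ for all $S$.
\end{lemma}
\begin{proof}
Every nontrivial cut of $G_j$ has value between $\gamma_J$ and $Wn^2/2$, so \eqref{eq:alpha} holds for $F=G_j$. The tree is independent of the $j$th pair of sketches, so Lemma~\ref{lem:block} applies to each block. An $h\times h$ block matrix has norm at most $h$ times the largest norm of a block. Hence w.h.p.\ $\|\wh M-P^\top L_{G_j}P\|=O(h\Lambda\theta)$. The graph $G_j$ is feasible in the minimization that defines $H'_j$, and therefore
\[
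\|P^\top(L_{H'_j}-L_{G_j})P\|=O(h\Lambda\theta).
\]

Fix $S$, and delete the tree edges provided by Lemma~\ref{lem:tree}. Give a node $C$ the label $\beta_C=1$ if its component contains a leaf in $S$, and $\beta_C=0$ otherwise. Then a leaf has label $1$ exactly when it is in $S$. For each non-root node, put $y_C=\sqrt{\alpha_C}\,(\beta_C-\beta_{\mathrm{parent}(C)})$, and put $y_C=0$ on the repeated copies of leaves. Telescoping along root-to-leaf paths gives
\[
\one_S=\beta_V\one_V+Py .
\]
The coordinate $y_C$ is nonzero only if the edge above $C$ was deleted. So $\|y\|^2\le q\cut_{H_j}(S)\le4q\cut_{G_j}(S)$. Since Laplacians annihilate $\one_V$,
\[
|\cut_{H'_j}(S)-\cut_{G_j}(S)|=|y^\top P^\top(L_{H'_j}-L_{G_j})Py|=O(qh\Lambda\theta)\cdot\cut_{G_j}(S).
\]
For $c_1$ large enough, this is at most $\eps_0\cut_{G_j}(S)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:matvec}]
The weights of $G_0$ lie in $[W,2W]$, so $H_0$ satisfies the hypothesis of Lemma~\ref{lem:refine}. Suppose its conclusion holds in iteration $j$. Since $\eps_0\le1/4$, for every $S$ we have
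\[
\cut_{G_{j+1}}(S)\le\cut_{G_j}(S)\le\cut_{H_{j+1}}(S)\le2\cut_{G_j}(S)\le4\cut_{G_{j+1}}(S).
\]
This is the hypothesis for iteration $j+1$. By induction and a union bound, with probability at least $1-1/n$ we have, for all $S$,
\[
\cut_{H'_J}(S)\in(1\pm\eps_0)\big(\cut_G(S)+\gamma_J|S||V\setminus S|\big).
\]

Recall that $\gamma_Jn^2\le\eps_0$ and that $G$ has integer weights. Two vertices in the same component of $G$ have minimum cut at least $1-\eps_0>1/2$ in $H'_J$. Two vertices in different components have minimum cut at most $(1+\eps_0)\eps_0/4<1/2$. So the algorithm deletes exactly the edges between components of $G$. Their total weight is at most $\frac12(1+\eps_0)\gamma_Jn^2\le\eps_0$.

After the deletion, a cut with $\cut_G(S)=0$ has value zero. A cut with $\cut_G(S)\ge1$ has value in $(1\pm2\eps_0)\cut_G(S)$. The final sparsification leaves a total relative error of at most $4\eps_0=\eps$.

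One sketch has $O(\ell B\log N)=O(\ell^2B)$ buckets, and there are $O(\ell)$ sketches. We have $B=O(\ell\Lambda/\theta^6)$ and $1/\theta=O(\ell^6/\eps)$. The number of sets $R$ is therefore $\eps^{-6}\ell^{O(1)}$, and all of them are drawn in the first line. If $W\le\poly(n)$, then every $H_j$ has polynomially bounded weight ratio, and all steps take polynomial time.
\end{proof}

Theorem~\ref{thm:main} follows by computing each vector $L_G\one_R$ with Fact~\ref{fact:sim}.

\section{Minimum Cut}

In this section $G$ is simple and unweighted, and $\lambda$ is its minimum cut value. A cut is \emph{non-singleton} if both sides have at least two vertices. We use the following structural result.

\begin{lemma}[Rubinstein, Schramm and Weinberg \cite{RSW18}]\label{lem:rsw}
In a simple graph, at most $O(n)$ edges lie in some non-singleton cut of value at most $3\lambda/2$.
\end{lemma}

\noindent\textbf{Algorithm} \textsc{Two-Round-Min-Cut}:
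\begin{enumerate}
\item In the first round, query all degrees and compute a $\frac1{10}$-sparsifier $H$ by Theorem~\ref{thm:main}. Let $\lambda_H$ be its minimum cut value. If $\lambda_H=0$, return a cut of value zero in $H$.
\item List the non-singleton cuts of $H$ with value at most $\frac{11}9\lambda_H$, for example by \cite{KS96}. Let $\cQ$ be the coarsest partition of $V$ that refines all of them.
\item In the second round, do the following $O(\log n)$ times for each $Q\in\cQ$. Hash the other parts into $2d_Q$ buckets, where $d_Q=\lceil2\cut_H(Q)\rceil$, and obtain the weight from $Q$ to each bucket with three cut queries. Estimate $w(Q,Q')$ by the smallest value of a bucket containing $Q'$.
\item Return the smaller of the best singleton cut and a minimum cut of the estimated graph on $\cQ$. If $|\cQ|=1$, skip the second round and return the best singleton cut.
\end{enumerate}

\begin{theorem}\label{thm:mincut}
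\textsc{Two-Round-Min-Cut} uses $n\log^{O(1)}n$ cut queries and returns a minimum cut of $G$ with probability $1-O(1/n)$.
\end{theorem}
\begin{proof}
Suppose $H$ is a $\frac1{10}$-sparsifier. If $\lambda_H=0$ the answer is correct, so assume $\lambda_H>0$. A minimum cut of $G$ has value at most $1.1\lambda\le\frac{11}9\lambda_H$ in $H$. It is thus a singleton cut or a union of parts of $\cQ$.

Every listed cut has value at most $\frac{11}{9}\cdot\frac{1.1}{0.9}\lambda<3\lambda/2$ in $G$. By Lemma~\ref{lem:rsw}, only $O(n)$ edges of $G$ join different parts. Hence $\sum_Qd_Q=O(n)$, and the second round makes $O(n\log n)$ queries. We abort if it would make more.

A part $Q$ is adjacent to at most $\cut_G(Q)\le d_Q$ other parts. In each repetition, the bucket containing $Q'$ has value at least $w(Q,Q')$, with equality with probability at least $1/2$. So w.h.p.\ the contracted graph on $\cQ$ is recovered exactly, and the returned cut is minimum.
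\end{proof}

\section{Conclusion and Open Questions}

We showed that one batch of $\wt O(n)$ cut queries determines all cuts of a graph up to $1\pm\eps$, for constant $\eps$ and polynomial weights. Several questions remain. Our dependence on $\eps$ is $\eps^{-6}$, against $\eps^{-2}$ for adaptive algorithms, and we have not tried to optimize the large power of the logarithm. Our sparsifier may use pairs that are not edges of $G$, and we do not know whether one round suffices to find a reweighted subgraph. It would also be interesting to know whether non-adaptive cut queries give spectral sparsifiers of unweighted graphs, and whether Theorem~\ref{thm:mincut} extends to weighted graphs.

\end{document}
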